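\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,geometry}
\newtheorem{Theorem}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\Q}{\mathbb Q}
\newcommand{\kk}{\Bbbk}
\newcommand{\Lp}{\mathbb L_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\fm}{\mathfrak m}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\head}[1]{\par\vspace{3mm}\noindent{\bf #1}}
\newcommand{\pf}[1]{\par\vspace{2mm}\noindent{\sl #1.}}
\newcommand{\step}[1]{\par\vspace{2mm}\noindent\emph{#1}}
\newcommand{\fin}{\hfill$\square$\par\vspace{3mm}}

\title{Homotopy Lie algebras without free subalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

A simply connected space $X$ with finite Betti numbers and finite Lusternik--Schnirelmann category is \emph{rationally hyperbolic} if its homotopy Lie algebra $L_X=\pi_*(\Omega X)\otimes\Q$ is infinite dimensional. The Avramov--F\'elix conjecture, which dates from 1982, predicts that $L_X$ then contains a free graded Lie algebra on two generators. This holds in category one, where $L_X$ is itself free.

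We show that it fails in category two. The counterexample is obtained from $S^3\vee S^3$ by attaching a sequence of cells whose dimensions may grow as fast as one likes. Its homotopy Lie algebra has two generators and global dimension two, and any two of its homogeneous elements satisfy a relation. The special case of the conjecture in which $X$ is a finite complex is not decided here.

The relations are found modulo a prime $p$. Part I introduces a class of restricted Lie algebras. Part II shows that one can impose a relation inside a prescribed subalgebra without leaving this class. Part III returns to characteristic zero and constructs the space.

\tableofcontents

\part{A class of restricted Lie algebras}

\section{Introduction}

Our main result is the following.

\begin{Theorem}\label{t1}
Given integers $N_1,N_2,\dots$, there is a CW complex
$$X=(S^3\vee S^3)\cup\bigcup_{i\geq1}e^{n_i},\qquad n_1<n_2<\cdots,\quad n_i\geq N_i,$$
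with every cell $e^{n_i}$ attached to $S^3\vee S^3$, such that
\begin{enumerate}
\item[(i)] $X$ is coformal, its category and rational category equal $2$, and $UL_X$ has global dimension $2$;
\item[(ii)] $L_X$ is infinite dimensional, and is generated by two elements of degree $2$;
\item[(iii)] $L_X$ contains no free graded Lie algebra on two generators.
\end{enumerate}
\end{Theorem}

The conjecture is not repaired by allowing other finitely presented Lie algebras in place of free ones.

\head{Corollary.} {\sl Every finitely presented graded subalgebra of $L_X$ is finite dimensional. If a map $Y\to X$ from a simply connected finite complex is injective in rational homotopy, then $L_Y$ is finite dimensional.}

\vspace{3mm}
The conjecture appears in \cite{Av} for local rings and in \cite{FHT82} for spaces; see \cite{F} and \cite{He} for its context. Free subalgebras have been found for rings of small codepth (\cite{Av}), for Golod spaces (\cite{AF}), and for various cell attachments (\cite{HL}, \cite{Bu}). Spaces of category two are studied in \cite{FHT84} and \cite{FT}. F\'elix and Halperin extend the case of category one to all connected spaces: by \cite[Theorem 1 and \S7]{FH}, a complete enriched Lie algebra is profree exactly when its quadratic model has category one.

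Several consequences of the conjecture are theorems. A hyperbolic $L_X$ has finite dimensional radical (\cite{FHJLT}), and an infinite dimensional connected graded Lie algebra of finite type and finite global dimension grows exponentially (\cite{FHT07}). Theorem \ref{t1} shows that free subalgebras do not account for these phenomena.

The outline of the construction is that of Golod \cite{Go}, and of Olshanskii's groups without free subgroups \cite{Ol}: list all pairs of elements, and impose a long relation on each pair in turn. (Infinitely many cells are also attached in Amann's counterexamples to the Omnibus conjecture \cite{Am}.) The difficulty is that the relations must be \emph{inert} in the sense of \cite{An} and \cite{HL}, so that the cells create no new homotopy. The usual test for inertness asks for leading words without overlaps. We cannot arrange this, because the relation has to lie in a subalgebra that we do not choose.

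In characteristic $p$ a restricted subalgebra of finite codimension behaves like a subgroup of finite index. We call a restricted Lie algebra \emph{good} if, by passing to such subalgebras and to associated graded algebras, it can be brought to a simple quadratic form. Theorem \ref{t2} produces inert relations with good quotient, so that the process can be repeated. Its role is similar to that of Wise's special quotient theorem for groups \cite{Wi}, and the quadratic form is modelled on Labute's mild presentations \cite{La}. No result from group theory is used.

\head{Conventions.} In Parts I and II the ground field is $\kk=\mathbb F_p$. Vector spaces are graded by some $\mathbb Z\times\mathbb Z^r$, and no signs are attached to the grading. The grade of a homogeneous element is its \emph{type}, and the first coordinate of the type is its \emph{degree}. The part $V_n$ of degree $n$ is finite dimensional, and $V(q)=\sum\dim V_n\,q^n$. We call $V$ \emph{large} if the numbers $\dim V_n$ are unbounded. All subspaces and bases are homogeneous.

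An \emph{algebra}, without qualification, is a restricted Lie algebra $K=K_{\geq1}$. Its subalgebras and ideals are restricted, while a \emph{Lie subspace} need only be closed under the bracket. We write $u(K)$ for the restricted enveloping algebra, $\Lp(V)$ for the free algebra on $V$, $\amalg$ for the free product, and
$$\chi_K=1/u(K)(q).$$
A \emph{free pair} is a pair of homogeneous elements that freely generate an ordinary free Lie algebra. The standard facts (A1)--(A4) are recalled in the Appendix.

\section{Inert systems and degenerations}

A \emph{system} is a finite list $R$ of homogeneous elements of specified positive degrees, and we put $R(q)=\sum_{r\in R}q^{\deg r}$. A subspace is regarded as a system by choosing a basis.

\head{Definition.} A system $R$ in an algebra $K$ is \emph{inert} if $\chi_{K/(R)}=\chi_K+R(q)$. An algebra is \emph{aspherical} if it is the quotient of a finitely generated free algebra by an inert system.

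\vspace{3mm}
The quotient of an aspherical algebra by an inert system is aspherical. For any presentation $U=T(V)/(R)$ the complex
\begin{equation}\label{res}
0\to U\otimes R\to U\otimes V\to U\to\kk\to0
\end{equation}
is exact except possibly at $U\otimes R$, and it is exact there if $1/U(q)=1-V(q)+R(q)$. Hence in an aspherical algebra a nonzero homogeneous $x$ has $x^{[p]}\neq0$. Otherwise (\ref{res}) would be a finite free resolution of $\kk$ over $\kk[x]/(x^p)$.

The first Lemma is a form of the Golod--Shafarevich inequality (cf.\ \cite{An}).

\begin{lem}\label{gs}
Let $R$ be a system in a connected graded associative algebra $U$ over any field, and let $U'=U/(R)$. If $U'(q)\leq(U(q)^{-1}+R(q))^{-1}$ coefficientwise, then equality holds.
\end{lem}

\pf{proof} If $C$ is a complement of $(R)$ in $U$, induction on the degree gives $U=C+CRU$. Thus $U(q)\leq U'(q)(1+R(q)U(q))$. It follows that the first nonzero coefficient of $U'(q)-U(q)/(1+R(q)U(q))$, if there is one, is positive. \fin

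A \emph{filtration} of $K$ is an increasing sequence of subspaces $\cF_l$, $l\in\mathbb Z$, which runs from $0$ to $K_n$ in finitely many steps in each degree $n$, and satisfies $[\cF_l,\cF_m]\subset\cF_{l+m}$ and $\cF_l^{[p]}\subset\cF_{pl}$. We say that $K$ \emph{degenerates} to the algebra $\gr K$. The \emph{level} $l$ is added to the type in $\gr K$, so that $r$ increases by one. A nonzero homogeneous $x$ has a level $l(x)$ and an initial form $\ini x\in\gr K$. Integer weights on the generators of a free algebra define a filtration on it and on its quotients.

\begin{lem}\label{lift}
Let $K$ be filtered, let $R=(r_i)$ be a system with $r_i\in\cF_{l_i}$, and let $R'$ consist of the classes of the $r_i$ in $\gr_{l_i}K$. If $R'$ is inert, then $R$ is inert and $K/(R)$ degenerates to $(\gr K)/(R')$.
\end{lem}

\pf{proof} There is a surjection $(\gr K)/(R')\to\gr(K/(R))$. Passing to $\gr$ does not change $\chi$, and so by Lemma \ref{gs} the two enveloping algebras have the same series. \fin

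\section{Bipartite algebras}

Let $A$ and $B$ be finite dimensional spaces in positive degrees, let $N\geq1$, and let $R\subset A^{\otimes N}\otimes B$ be a subspace. Read $a_1\otimes\dots\otimes a_N\otimes b$ as $[a_1,[\dots,[a_N,b]\dots]]$, and put
$$K(A,B,R)=\Lp(A\oplus B)/(R).$$
With $G=\Lp(A)$, $T=T(A)$ and $M=(T\otimes B)/(T\otimes R)$, universal properties give
$$K(A,B,R)=G\ltimes\Lp(M).$$
Since $M(q)=(B(q)-R(q))/(1-A(q))$, this algebra has $\chi=1-A(q)-B(q)+R(q)$. So $R$ is inert and $K(A,B,R)$ is aspherical.

\head{Definition.} $R$ is \emph{entangled} if it contains no nonzero tensor $\alpha\otimes m$ with $\alpha\in A^{\otimes i}$, $m\in A^{\otimes(N-i)}\otimes B$ and $1\leq i\leq N$. If $R$ is entangled and $N=1$, the algebra $K(A,B,R)$ is \emph{bipartite}.

\vspace{3mm}
It is enough to test homogeneous $\alpha$ and $m$, as one sees by taking extreme components. In a bipartite algebra the roles of $A$ and $B$ can be exchanged. Finitely generated free algebras are bipartite, and so is the free product of two bipartite algebras.

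Upper indices on $T$ and $M$ will denote length in $A$. The module $M^{\geq N}=T\otimes M^N$ is free. If $R$ is entangled and $0\neq m\in M^{N-i}$, $1\leq i\leq N$, then multiplication by $m$ embeds $A^{\otimes i}$ in $M^N$. Therefore
\begin{equation}\label{split}
T^{\geq i}\to M^{\geq N},\quad a\mapsto am,\qquad\mbox{is a split injection of $T$-modules.}
\end{equation}

Now let $G_1\subset G$ be a subalgebra of finite codimension, and $K_1=G_1\ltimes\Lp(M)$. By (A1) and (A2), $G_1=\Lp(A_1)$ with $\dim A_1<\infty$. Over $T_1=T(A_1)$ the module $M$ is finitely generated, and it has a minimal resolution
$$0\to T_1\otimes R_1\stackrel{d}{\longrightarrow}T_1\otimes B_1\to M\to0.$$
Thus $K_1=\Lp(A_1\oplus B_1)/(dR_1)$. Denote by $d_1:R_1\to A_1\otimes B_1$ the linear part of $d$.

\begin{lem}\label{sub}
Let $R$ be entangled. Suppose that $N=1$, or that $G_1=G_{\geq n}$ with $n$ so large that $G_1\subset T^{\geq N}$.
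\begin{enumerate}
\item[(i)] The composite $R_1\to A_1\otimes B_1\to A_1\otimes(M/M^{\geq N})$ sends each nonzero element to a tensor of rank at least $2$.
\item[(ii)] With weight $-1$ on $A_1$ and $0$ on $B_1$, the algebra $K_1$ degenerates to the bipartite algebra $K(A_1,B_1,d_1R_1)$.
\end{enumerate}
\end{lem}

\pf{proof} (i) The $T_1$-module $\overline M=M/M^{\geq N}$ is trivial, and the composite is the natural map $\mathrm{Tor}_1^{T_1}(\kk,M)\to\mathrm{Tor}_1^{T_1}(\kk,\overline M)$. Since $M^{\geq N}$ is $T_1$-free, there is an exact sequence
$$0\to R_1\to A_1\otimes\overline M\stackrel{\delta}{\longrightarrow}M^{\geq N}/T_1^+M^{\geq N},\qquad\delta(a\otimes m)=am.$$
In particular $\dim R_1<\infty$. Suppose that $\ker\delta$ contains a nonzero $a\otimes m$. We may assume that $m$ lies in some $M^{N-i}$. This is automatic if $N=1$, and in the other case the sequence is graded by length. By (\ref{split}), $a\in T_1^+T^{\geq i}\subset T_1^+T^+$. But $T=T_1\otimes E$ as in (A1), so that $T_1\cap T_1^+T^+=(T_1^+)^2$. Hence $a=0$, a contradiction.

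(ii) This follows from (i) and Lemma \ref{lift}. \fin

Part (i) of the next Lemma is a substitute for M.~Hall's theorem on virtual free factors of free groups.

\begin{lem}\label{hall}
Let $K=K(A,B,R)$ be bipartite.
\begin{enumerate}
\item[(i)] Each nonzero homogeneous $v\in\Lp(A)$ lies in a subalgebra $K_1$ of finite codimension which degenerates to $S\amalg\Lp(z)$, where $S$ is bipartite and $z=\ini v$.
\item[(ii)] Each $K_{\geq c}$ becomes bipartite after two degenerations.
\end{enumerate}
\end{lem}

\pf{proof} (i) Choose $n$ greater than every degree in $v\otimes B$, and let $G_1$ be generated by $v$ and $G_{\geq n}$. We may take $A_1=\kk v\oplus A'$ with $A'\subset G_{\geq n}$. Let $r\in R_1$ be nonzero and homogeneous. For degree reasons its image in $A_1\otimes B$ lies in $v\otimes B$ or in $A'\otimes B$, and Lemma \ref{sub}(i) excludes the first case. So the component of $d_1r$ in $A'\otimes B_1$ has rank at least $2$. These components form an entangled space $R'\cong R_1$. Give $v$, $A'$ and $B_1$ the weights $-2$, $-1$ and $0$. Lemma \ref{lift} then gives $\gr K_1=K(A',B_1,R')\amalg\Lp(z)$.

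(ii) Apply Lemma \ref{sub} with $G_1=G_{\geq c}$. Then $K_{\geq c}=(K_1)_{\geq c}$ degenerates to $(\gr K_1)_{\geq c}$. Exchange $A_1$ and $B_1$ to write $\gr K_1=\Lp(B_1)\ltimes\Lp(M')$, with $M'$ in degrees $\geq c$. Then $(\gr K_1)_{\geq c}=\Lp(B_1)_{\geq c}\ltimes\Lp(M')$, and Lemma \ref{sub} applies again. \fin

\section{Good algebras}

\head{Definition.} The \emph{good} algebras form the smallest class which contains the bipartite algebras and obeys the two rules:
\begin{enumerate}
\item[(G1)] an algebra that degenerates to a good algebra is good;
\item[(G2)] an aspherical algebra with a good subalgebra of finite codimension is good.
\end{enumerate}

\head{Example.} By Lemma \ref{sub}, $K(A,B,R)$ is good for every $N$ when $R$ is entangled.

\begin{lem}\label{cent}
For each good algebra $K$ there is an integer $n_0$, equal to $1$ if $K$ is bipartite, such that for $n\geq n_0$:
\begin{enumerate}
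\item[(i)] if $x\in K$ is nonzero and homogeneous, the kernel of $\ad x$ in $K_n$ has dimension at most $1$;
\item[(ii)] the Lie subspace generated by two independent homogeneous elements of $K_n$ contains a free pair, and hence is large.
\end{enumerate}
\end{lem}

\pf{proof} Both properties pass from $\gr K$ to $K$, with the same $n_0$, by taking initial forms. They also pass from a subalgebra $K_1$ of finite codimension to an aspherical $K$. Indeed $K_1$ and $K$ agree in high degrees, and an iterated $p$-th power of $x$ is a nonzero element of $K_1$ which commutes with $\ker\ad x$.

It remains to treat a bipartite $K=G\ltimes\Lp(M)$. We may add length in $B$ to the type, since this is a degeneration. Each homogeneous element then lies in $G$ or in $\Lp(M)$. A nonzero homogeneous $x\in G$ acts injectively on $M$: take shortest components, and use (\ref{split}) and the freeness of $M^{\geq1}$. It also acts injectively on each $M^{\otimes s}$, as the component whose first factor has greatest degree shows. So it acts injectively on $\Lp(M)$.

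Consequently, for any $x$ as in (i), $\ker\ad x$ lies in the same factor as $x$. It is free by (A2) and has nonzero centre, and so it has one generator. This proves (i).

By (i), the elements $u,v$ in (ii) do not commute. If they lie in the same factor, they are a free pair by (A2). Suppose $u\in G$ and $v\in\Lp(M)$. Then $v$ and $[u,v]$ have the same length in $B$ and different degrees. They cannot lie in a subalgebra with one homogeneous generator, and so they are a free pair. \fin

\begin{lem}\label{prod}
Let $S=K(A,B,R)$ be bipartite.
\begin{enumerate}
\item[(i)] If $K_1\subset K$ has finite codimension, its preimage under $S\amalg K\to K$ is $S'\amalg K_1$. Here $S'$ is bipartite, lies in the ideal generated by $S$, and is free if $R=0$.
\item[(ii)] If $K$ is good, so is $S_{\geq c}\amalg K$ for each $c\geq1$.
\end{enumerate}
\end{lem}

\pf{proof} (i) Use the notation of (A1). The preimage is generated by $K_1$ and $\ad(E)(A\oplus B)$. For $r\in R$, the Leibniz rule writes $\ad(t^\alpha)r$ as an element of $(E\otimes A)\otimes(E\otimes B)$. The component of $\sum_\beta\ad(t^\beta)r_\beta$ in $(t^\alpha\otimes A)\otimes(1\otimes B)$ is $r_\alpha$. Hence these elements form an entangled space $R'\cong E\otimes R$. Put $S'=K(E\otimes A,E\otimes B,R')$. Then $S'\amalg K_1$ maps onto the preimage, and by (A1) and (A3) both have $\chi=E(q)(\chi_S+\chi_K-1)$.

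(ii) For $c=1$, use induction on the construction of $K$. Rule (G1) is covered by (A3), and rule (G2) by (i). The general case then follows from Lemma \ref{hall}(ii) and (A3). \fin

\part{Inert relations in a prescribed subalgebra}

One relation in $K$ becomes finitely many relations in a subalgebra of finite codimension. We record these as a single relation with coefficients in a finite local ring, and follow it through the steps that lead from a good algebra to a bipartite one.

\section{Families}

\emph{In this section $K$ is a good algebra.}

\vspace{2mm}
A \emph{parameter ring} is a finite dimensional commutative graded $\kk$-algebra $\cO=\kk\oplus\fm$, with $\fm$ in negative degrees and $o^p=0$ for all $o\in\fm$. A \emph{tangent vector} is a homogeneous $\lambda\in\cO^\vee$ which vanishes on $1$ and on $\fm^2$.

Let $\xi\in K\otimes\cO$ be homogeneous of degree $d>0$. Its \emph{coefficients} are the elements $\lambda(\xi)\in K$, where $\lambda$ runs through a basis of $\cO^\vee$. They form a system with series $q^d\cO^\vee(q)$, and we write $(\xi)$ for the ideal they generate. The \emph{coordinates} of $\xi$ are the elements of $\cO$ obtained in the same way from $K^\vee$. Its \emph{reduction} modulo $\fm$ is written $\bar\xi\in K$, and $\xi$ is \emph{regular} if $\bar\xi\neq0$.

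A tangent vector $\lambda$ and an element $y\in K$ of the same type define a map
$$D_{\lambda,y}(\xi)=\lambda(\xi)-[y,\bar\xi\,],\qquad\mbox{which satisfies}\quad D[\xi,\eta]=[D\xi,\bar\eta]+[\bar\xi,D\eta].$$

\head{Definition.} (i) A set of regular elements is \emph{separating} if no $D_{\lambda,y}$ with $\lambda\neq0$ vanishes on it.

(ii) A \emph{family} in $K$ is a Lie subspace $\cH\subset(K\otimes\cO)_{\geq1}$, over $\kk$. Its reduction is denoted by $H\subset K$. The family is \emph{effective} if $H$ is large and $\cH$ contains a separating set.

(iii) A family \emph{can be filled} if it contains a homogeneous $\xi$ whose coefficients are inert and for which $K/(\xi)$ is good.

\vspace{3mm}
There are only finitely many pairs $(\lambda,y)$ with $\lambda\neq0$, and so an effective family contains a finite separating set. Taking $y=0$ shows that the coordinates of a separating set generate $\cO$. When $\cO=\kk$, an effective family is simply a large Lie subspace.

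\begin{lem}\label{ideal}
Let $\{\eta_i\}$ be a separating set in an effective family $\cH$.
\begin{enumerate}
\item[(i)] Suppose $\xi_1,\xi_2,\xi_3\in\cH$ are homogeneous of the same degree $n\geq n_0$, with independent reductions. Then the regular elements among the $\xi_j$ and $[\eta_i,\xi_j]$ form a separating set.
\item[(ii)] A Lie ideal of $\cH$ with nonzero reduction is effective. In particular each $\cH_{\geq n}$ is effective.
\end{enumerate}
\end{lem}

\pf{proof} (i) Suppose that $\lambda\neq0$ and that $D=D_{\lambda,y}$ vanishes on the $\xi_j$. Choose $i$ with $D\eta_i\neq0$. By Lemma \ref{cent}(i), some $\bar\xi_j$ commutes with neither $\bar\eta_i$ nor $D\eta_i$. Then $[\eta_i,\xi_j]$ is regular, and $D[\eta_i,\xi_j]=[D\eta_i,\bar\xi_j]\neq0$.

(ii) The reduction contains $[x,H]$ for some nonzero homogeneous $x$, and so it is large by Lemma \ref{cent}(i). Now apply (i) with the $\xi_j$ in the ideal. \fin

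\subsection{Subalgebras of finite codimension}

If $o\in\fm$ and $y\in K$ have opposite types, then
$$\exp(o\ad y)=\sum_{j<p}o^j(\ad y)^j/j!$$
is an automorphism of the Lie algebra $K\otimes\cO$, because $o^p=0$.

Let $K_1\subset K$ have finite codimension, with $t_1,\dots,t_s$ and $E$ as in (A1). Give $\tau_i$ the type opposite to that of $t_i$, and put
$$\cO_1=\cO[\tau_1,\dots,\tau_s]/(\tau_1^p,\dots,\tau_s^p),\qquad g=\exp(\tau_1\ad t_1)\cdots\exp(\tau_s\ad t_s).$$
A tangent vector $\lambda_1$ of $\cO_1$ amounts to a pair $(\lambda,t)$, where $\lambda=\lambda_1|_{\cO}$ and $t=\sum\lambda_1(\tau_i)t_i$. For $\xi\in K\otimes\cO$ we have
\begin{equation}\label{ks}
D_{\lambda_1,y}(g\xi)=D_{\lambda,\,y-t}(\xi).
\end{equation}

\begin{lem}\label{restr}
Suppose that $K$ is aspherical, that $K_1$ is good, and that $I\subset K_1$ is an ideal of $K$. If $\cH\subset I\otimes\cO$ is an effective family in $K$, then $g\cH\subset K_1\otimes\cO_1$ is an effective family in $K_1$ with the same reduction. If $g\cH$ can be filled, so can $\cH$.
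\end{lem}

\pf{proof} Suppose that (\ref{ks}) vanishes for all regular $\xi\in\cH$, with $y\in K_1$. Then $\lambda=0$, and so $y-t$ commutes with $H$. By Lemma \ref{cent}(i), $t=y\in K_1$, whence $t=0$. Thus $g\cH$ is effective.

Up to nonzero scalars, the coefficients of $g\xi$ are obtained by applying the $\ad(t^\alpha)$ to those of $\xi$. Since $u(K)=u(K_1)E$, the ideal $(g\xi)$ of $K_1$ equals the ideal $(\xi)$ of $K$. If $g\xi$ has degree $d$ and inert coefficients, then
$$E(q)\chi_{K/(\xi)}=\chi_{K_1/(g\xi)}=\chi_{K_1}+q^d\cO_1^\vee(q)=E(q)\big(\chi_K+q^d\cO^\vee(q)\big).$$
So the coefficients of $\xi$ are inert, and $K/(\xi)$ is aspherical. Now apply (G2). \fin

\subsection{Degenerations}

Integer weights on a list of homogeneous generators of $\fm$ define a filtration of $\cO$, in which $\cF_l$ is spanned by the monomials of weight $\leq l$. Then $\gr\cO$ is a parameter ring. It is generated by the classes of these generators, each taken in the level given by its weight.

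If $K$ is also filtered, then $\gr(K\otimes\cO)=\gr K\otimes\gr\cO$. Use a basis of $\cO$ whose initial forms are a basis of $\gr\cO$. The coefficients of $\ini\xi$ are then classes of the coefficients of $\xi$. So Lemma \ref{lift} and (G1) give:
\begin{equation}\label{grfill}
\mbox{if a family contained in $\gr\cH$ can be filled, then so can $\cH$.}
\end{equation}
The point is to choose the filtration of $\cO$ so that effectiveness is not lost. The argument resembles Ribet's choice of a lattice with nonsplit reduction \cite{Ri}.

\begin{lem}\label{degen}
Suppose that $K$ is filtered and that $\gr K$ is good. Let $\cH$ be an effective family in $K$, and let $v\in H$ be nonzero and homogeneous. Then there is an effective family $\cH'$ in $\gr K$ such that $\ini v\in H'$, and such that $\cH$ can be filled if $\cH'$ can.
\end{lem}

\pf{proof} Choose a separating set $\xi_1,\dots,\xi_m$ in $\cH$. Enlarge it so that $v$ is one of the $\bar\xi_i$, and so that two of the $\ini\bar\xi_i$ are independent and have the same degree, at least the integer $n_0$ for $\gr K$. Fix a basis $\{e\}$ of $K$ whose initial forms are a basis of $\gr K$, and write
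$$\xi_i=\bar\xi_i\otimes1+\sum_e e\otimes o_{i,e},\qquad o_{i,e}\in\fm,\qquad l_i=l(\bar\xi_i).$$
The $o_{i,e}$ generate $\cO$. Give $o_{i,e}$ the weight $l_i-l(e)$. This defines the smallest multiplicative filtration of $\cO$ for which each $\xi_i\in\cF_{l_i}(K\otimes\cO)$. By construction, the coordinates of the elements $\xi_i'=\ini\xi_i$ generate $\gr\cO$, and $\xi_i'$ has reduction $\ini\bar\xi_i$.

Let $\Gamma$ be the group generated by the automorphisms $\gamma=\exp(o\ad y)$. These preserve reductions and the ideals $(\xi)$. They also preserve separating sets, since $\lambda(\gamma\xi)=\lambda(\xi)+\lambda(o)[y,\bar\xi\,]$ for a tangent vector $\lambda$. We may therefore move $\cH$ and the $\xi_i$ by $\Gamma$. The orbit of $(\xi_1,\dots,\xi_m)$ is finite, and so we may assume that the filtration of $\cO$ is minimal, for inclusion, among those arising from this orbit.

We claim that the $\xi_i'$ are then separating. Suppose that $D_{\lambda,y'}$ vanishes on them, with $\lambda\neq0$. Choose a homogeneous $o\in\fm$ with $\lambda(\ini o)=1$, and a homogeneous $y\in\cF_{-l(o)}K$ representing $y'$. The automorphism $\gamma=\exp(-o\ad y)$ preserves the filtration of $K\otimes\cO$. Hence the filtration of $\cO$ defined by the $\gamma\xi_i$ is contained in the given one, and by minimality they are equal. So the coordinates of the $\ini(\gamma\xi_i)$ generate $\gr\cO$. But
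$$\lambda(\ini(\gamma\xi_i))=D_{\lambda,y'}(\xi_i')=0,$$
and a nonzero tangent vector cannot vanish on a set of generators. This proves the claim.

Let $\cH'$ be generated by the $\xi_i'$. Its reduction is large by Lemma \ref{cent}(ii), and (\ref{grfill}) completes the proof. \fin

\section{The filling theorem}

\begin{Theorem}\label{t2}
Every effective family in a good algebra can be filled. In particular, a large Lie subspace of a good algebra $K$ contains inert elements $w$, of arbitrarily high degree, for which $K/(w)$ is good.
\end{Theorem}

The next two subsections treat special cases, and the third reduces the Theorem to these.

\subsection{Free algebras}

\begin{Prop}\label{free}
An effective family $\cH\subset F\otimes\cO$ in a finitely generated free algebra $F$ can be filled.
\end{Prop}

\pf{proof} Choose a nonempty separating set $\eta_1,\dots,\eta_m$, in which $\eta_1$ has the greatest degree, $c$. Let $b$ be the top degree of $\cO^\vee$, and put
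$$\kappa=3(m+1)\cdot\dim\cO\cdot\dim u(F)_{\leq2c}.$$
Since $H$ contains a free pair, there are an integer $n>b+2c$ and a subspace $W\subset H_n$, of a single type, with $\dim W\geq\kappa+6$.

Write $F_{\geq n}=\Lp(V)$. Then $V$ is finite dimensional, and $V_j=F_j$ for $n\leq j<2n$. By Lemma \ref{restr} it is enough to fill
$$\cH_1=g\cH_{\geq n}\subset\Lp(V)\otimes\cO_1.$$
Choose homogeneous $\xi_1,\xi_2,\xi_3\in\cH_n$ with independent reductions. Let $v_1,\dots,v_s$ be the images under $g$ of the separating set in Lemma \ref{ideal}(i). Thus $s\leq3(m+1)$, and the degree $d_i$ of $v_i$ lies in $[n,n+c]$. Denote by $v_i^{\rm lin}\in V\otimes\cO_1$ the part of $v_i$ of length one in $V$.

\step{Step One. The coordinates of the $v_i^{\rm lin}$ generate $\cO_1$.}

Let $\lambda_1=(\lambda,t)$ be a tangent vector of degree $e$ which vanishes on these coordinates. If $e>b$, then $\lambda=0$. If $e\leq b$, then $\lambda_1(v_i)$ has degree $<2n$, and so it equals $\lambda_1(v_i^{\rm lin})=0$. By (\ref{ks}) we again have $\lambda=0$.

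If now $t\neq0$, then $e<n$. So each $\lambda_1(g\xi_j)=[t,\bar\xi_j]$ has degree $<2n$, and therefore vanishes. This contradicts Lemma \ref{cent}(i). Hence $\lambda_1=0$.

\step{Step Two. A degeneration that makes some elements of $\cH_1$ constant.}

Give $V_j$ the weight $f(j)=-j^2-C$, where $C$ is a large integer. Give each coordinate of $v_i^{\rm lin}$ of degree $-e<0$ the weight
$$f(d_i)-f(d_i+e)=2d_ie+e^2.$$
By Step One this defines a filtration of $\cO_1$, independent of $C$. The function $2(n+c)e+e^2$ is superadditive in $e$, and so it bounds the level of every element of degree $-e$.

Take $C$ so large that, in each element of $\Lp(V)\otimes\cO_1$ of degree $d\in[n,n+2c]$, the terms of length $\geq2$ have level $<f(d)$. Then $v_i'=\ini v_i$ is a regular element of $V\otimes\gr\cO_1$, and the coordinates of the $v_i'$ generate $\gr\cO_1$.

Now let $\zeta\in\cH_1$ be regular of degree $n'=n+2c$. A term of $\zeta$ in $V_{n'+e}\otimes\cO_1$, $e>0$, has level at most
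$$f(n'+e)+2(n+c)e+e^2=f(n')-2ce<f(n').$$
Therefore $\ini\zeta=\bar\zeta\otimes1$, and so $H_{n'}\otimes1\subset\gr\cH_1$.

\step{Step Three. The relation.}

Let $A_0\subset V$ be spanned by the coefficients of the $v_i'$. Its part of degree $n'$ comes from elements of $(\gr\cO_1)^\vee$ of degree $\leq2c$, and so has dimension at most $\kappa$. By Lemma \ref{cent}(i), the space $(\ad\bar\eta_1)^2W\subset H_{n'}$ has dimension at least $\kappa+4$. It therefore contains elements $z_1,\dots,z_4$, all of one type, which are independent modulo $A_0$. Put $A=A_0\oplus\kk z_3\oplus\kk z_4$, and let $B$ be a complement of $A$ in $V$ containing $z_1$ and $z_2$. Set
$$a=(v_1'\cdots v_s')^\ell\in A^{\otimes s\ell}\otimes\gr\cO_1.$$
If $P_i$ is the span of the coordinates of $v_i'$, then the coordinates of $a$ span $(P_1\cdots P_s)^\ell$. Each $P_i$ contains $1$, and together they generate $\gr\cO_1$. So for large $\ell$ this span is all of $\gr\cO_1$. This means that $\mu\mapsto\mu(a)$ is injective on $(\gr\cO_1)^\vee$.

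The element
$$\xi'=[z_3,\ad(a)z_1]+[z_4,\ad(a)z_2]$$
is homogeneous and lies in $\gr\cH_1$. Its coefficients are the tensors
$$z_3\otimes\mu(a)\otimes z_1+z_4\otimes\mu(a)\otimes z_2\ \in\ A^{\otimes(s\ell+1)}\otimes B.$$
For every $\mu\neq0$, this tensor has rank $2$ across each cut. Hence the coefficients are a basis of an entangled space $R$. They are inert, and the quotient $K(A,B,R)$ is good. By (\ref{grfill}), $\cH_1$ can be filled. \fin

\subsection{Algebras with a free factor}

\begin{Prop}\label{factor}
Let $K=S\amalg\Lp(z)$ with $S$ bipartite, and let $I$ be the ideal generated by $z$. An effective family $\cH$ in $K$ with $H\cap I\neq0$ can be filled.
\end{Prop}

\pf{proof} Choose a regular $\eta\in\cH$ with $\bar\eta\in I$. Its image in $(K/I)\otimes\cO$ has coordinates in $\fm$. So $(\ad\eta)^j\cH\subset I\otimes\cO$ when $\fm^j=0$. By Lemma \ref{cent}(i), $(\ad\bar\eta)^jH\neq0$. Thus, by Lemma \ref{ideal}(ii), we may assume that $\cH\subset I\otimes\cO$.

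Choose a separating set $\xi_1,\dots,\xi_m$ in which $\bar\xi_1$ and $\bar\xi_2$ are independent and of the same degree. Let $d$ bound the degrees of the $\xi_i$ and those in $\cO^\vee$, and put $c=2d+1$. By Lemma \ref{prod}, the preimage of $S_{\geq c}$ in $K$ is a good algebra
$$K_1=S_{\geq c}\amalg F,$$
where $F\subset I$ is free and finitely generated. By Lemma \ref{restr} it is enough to fill $g\cH$. Let $\pi:K_1\to F$ be the retraction that kills $S_{\geq c}$. It is injective in degrees $<c$.

\step{Step One. The family $\pi g\cH$ is effective in $F$.}

Its reduction is large by Lemma \ref{cent}(ii). Suppose that $D_{\lambda_1,y}$ vanishes on the $\pi g\xi_i$, where $\lambda_1=(\lambda,t)$ and $y\in F$ have degree $e$.

If $e\leq d$, the elements $D_{\lambda_1,y}(g\xi_i)$ have degree $<c$, and so they vanish in $K_1$. By (\ref{ks}), $\lambda=0$ and $y-t$ commutes with $\bar\xi_1$ and $\bar\xi_2$. Hence $t=y\in K_1$, and $t=0$.

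If $e>d$, then $\lambda=0$. We take the $t_i$ in $S_{<c}$, and put $Q=S/S_{\geq c}$. The map $K_1\to Q\amalg\Lp(z)$ factors through $\pi$, and so $[t-y,\bar\xi_1]=0$ in $Q\amalg\Lp(z)$. Let $v$ be the nonzero component of $\bar\xi_1$ of least length in $z$. Since $y\in I$, we obtain $tv=vt$. In
$$U=u(Q\amalg\Lp(z))=u(Q)\oplus\big(u(Q)\otimes z\otimes U\big)$$
write $v=\sum a_jzb_j$, with the $b_j$ homogeneous and independent, and the $a_j\in u(Q)$ nonzero of degree $<d$. The first factors in $tv$ have degree $>d$, while those in $vt$ have degree $<d$. Therefore each $ta_j=0$. But $a_j$ involves only basis elements of $Q$ of degree less than that of $t$. The Poincar\'e--Birkhoff--Witt theorem now forces $t=0$.

\step{Step Two. Completion of the proof.}

By Proposition \ref{free} there is a homogeneous $\xi\in g\cH$ such that $\pi\xi$ has inert coefficients in $F$ and $F/(\pi\xi)$ is good. By (A3) these coefficients are inert in $S_{\geq c}\amalg F$. The quotient $S_{\geq c}\amalg(F/(\pi\xi))$ is good by Lemma \ref{prod}(ii).

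Grade $K_1$ by giving $F$ weight $0$, and each element of $S_{\geq c}$ the negative of its degree. For the resulting filtration $\gr K_1=K_1$, and the class in level $0$ of an element is its image under $\pi$. By Lemma \ref{lift} and (G1), $\xi$ fills $g\cH$. \fin

\subsection{Proof of Theorem \ref{t2}}

We argue by induction on the construction of the good algebra. Rule (G1) is covered by Lemma \ref{degen}. Rule (G2) is covered by Lemma \ref{restr}, applied to $\cH_{\geq n}$ and $I=K_{\geq n}$ for large $n$. So let $\cH$ be an effective family in a bipartite algebra $K=G\ltimes\Lp(M)$.

\step{Step One. Reduction to the case $H\cap G\neq0$.}

Suppose some homogeneous $v\in H$ is not in $\Lp(M)$. Give $B$ weight $-1$ and $A$ weight $0$. Then $\gr K=K$ and $\ini v\in G$, and we apply Lemma \ref{degen}.

Suppose instead that $H\subset\Lp(M)$. Choose homogeneous $u_1,u_2\in H$ which do not commute, and $n>\deg[u_1,u_2]$. Let $K_1=G_{\geq n}\ltimes\Lp(M)$, presented and filtered as in Lemma \ref{sub}. The retraction $\pi:K_1\to\Lp(B_1)$ that kills $A_1$ is injective in degrees $<n$. So $\pi u_1$ and $\pi u_2$ do not commute, and they are a free pair. Hence $\pi v\neq0$ for some homogeneous $v\in H_{\geq n}$, and then $\ini v=\pi v$. Apply Lemma \ref{restr} to $\cH_{\geq n}$, and then Lemma \ref{degen}. It remains to fill an effective family in $K(A_1,B_1,d_1R_1)$ whose reduction contains a nonzero element of $\Lp(B_1)$. Exchange $A_1$ and $B_1$.

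\step{Step Two. The case $H\cap G\neq0$.}

Choose a nonzero homogeneous $v\in H\cap G$. Lemma \ref{hall}(i) gives a subalgebra $K_1$, containing $v$ and some $K_{\geq n}$, with $\gr K_1=S\amalg\Lp(z)$ and $z=\ini v$. By Lemma \ref{restr} it is enough to fill an effective family in $K_1$ with reduction $H_{\geq n}$.

Since $\gr H_{\geq n}$ is large, there is a homogeneous $h\in H_{\geq n}$ with $[z,\ini h]\neq0$. Apply Lemma \ref{degen} to the element $[v,h]\in H_{\geq n}$. We obtain an effective family in $S\amalg\Lp(z)$ whose reduction contains $[z,\ini h]$. It can be filled by Proposition \ref{factor}.

\vspace{2mm}
This proves the first assertion. For the second, take $\cO=\kk$ and the family $H_{\geq n}$. \fin

\part{A space of category two}

\section{Passage to characteristic zero}

Let $\mathbb L(x,y)$ be the ordinary free Lie algebra over $\Q$ on two generators of degree $1$. Fix a prime $p$, and put $\Lambda=\mathbb Z_{(p)}$.

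\head{Definition.} A list $w_1,\dots,w_m$ of homogeneous elements of $\mathbb L(x,y)$, of degrees $d_i$ and with quotient $L(m)=\mathbb L(x,y)/(w_1,\dots,w_m)$, is \emph{admissible} if
\begin{equation}\label{series}
UL(m)(q)=\Big(1-2q+\sum_{i}q^{d_i}\Big)^{-1},
\end{equation}
and there is a $\Lambda$-free graded Hopf algebra $U$ with $U\otimes\Q=UL(m)$ and $U\otimes\kk=u(K)$, where $K$ is good.

\vspace{3mm}
The empty list is admissible, with $U$ the tensor algebra over $\Lambda$ on $x$ and $y$.

\begin{Prop}\label{zero}
Suppose that $w_1,\dots,w_m$ is admissible, and that $P\subset L(m)$ is a large graded subalgebra.
\begin{enumerate}
\item[(i)] $P$ contains a free pair.
\item[(ii)] There are elements $w_{m+1}$ of arbitrarily high degree, representing nonzero elements of $P$, for which $w_1,\dots,w_{m+1}$ is admissible.
\end{enumerate}
\end{Prop}

\pf{proof} In each degree $P\cap U$ is a direct summand of $U$. It is closed under brackets and consists of primitive elements. So its reduction modulo $p$ is a Lie subspace $H\subset K$ with the same dimensions as $P$.

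(i) By Lemma \ref{cent}(ii), $H$ contains a free pair. Any homogeneous lifts to $P\cap U$ form a free pair, because independence modulo $p$ implies independence over $\Q$.

(ii) By Theorem \ref{t2} there is an inert $\bar w\in H$, of arbitrarily high degree $d$, with $K/(\bar w)$ good. Lift it to a homogeneous $w\in P\cap U$, which is nonzero, and put $U'=U/(w)$. This is a Hopf algebra with $U'\otimes\Q=U(L(m)/(w))$ and $U'\otimes\kk=u(K/(\bar w))$. Coefficientwise,
$$(U'\otimes\Q)(q)\leq(U'\otimes\kk)(q)=\big(UL(m)(q)^{-1}+q^d\big)^{-1}.$$
By Lemma \ref{gs}, equality holds. Hence $U'$ is $\Lambda$-free, and any homogeneous representative $w_{m+1}$ of $w$ will do. \fin

\section{The counterexample}

\pf{proof of Theorem \ref{t1}} We construct a sequence $w_1,w_2,\dots$ whose initial segments are admissible, with strictly increasing degrees $d_i\geq\max(N_i,i+5)$. For any finite or infinite sequence of such degrees,
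$$\sum_i(2/3)^{d_i}\leq3\,(2/3)^6<1/3.$$
So $1-2q+\sum q^{d_i}$ has a zero in $(0,2/3)$, and its inverse has radius of convergence less than $1$. By the Poincar\'e--Birkhoff--Witt theorem, a Lie algebra whose enveloping algebra has this series is large.

List the countably many pairs of homogeneous elements of $\mathbb L(x,y)$. Suppose that $w_1,\dots,w_m$ have been chosen. Take the first pair in the list whose image in $L(m)$ is a free pair; there is one by Proposition \ref{zero}(i). Let $P$ be the subalgebra it generates, and choose $w_{m+1}$ by Proposition \ref{zero}(ii). This pair is not free in $L(m+1)$, nor in any quotient of it. By induction, none of the first $m$ pairs is free in $L(m)$. Therefore
$$L=\mathbb L(x,y)/(w_1,w_2,\dots)$$
contains no free pair.

The surjection $L(m)\to L$ is bijective in degrees $<d_{m+1}$. So (\ref{series}) holds for $L$, with the infinite sum. It follows that $L$ is infinite dimensional. It also follows that the complex (\ref{res}) for $UL$ is exact. Since $L$ is not free, $UL$ has global dimension exactly $2$.

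Now double all degrees, so that $\mathbb L(x,y)=L_{S^3\vee S^3}$. A nonzero multiple of $w_i$ is represented by a map $S^{2d_i+1}\to S^3\vee S^3$. Use it to attach a cell of dimension $n_i=2d_i+2$. The resulting complex $X$ has finite type, and it has the Lie model
$$\big(\mathbb L(x,y,e_1,e_2,\dots),\partial\big),\qquad\partial e_i=w_i$$
(\cite[\S24]{FHT}). By (\ref{series}) and (A4), the model of the subcomplex $X(m)$ containing the first $m$ cells maps quasi-isomorphically onto $L(m)$. Passing to direct limits shows that $X$ is coformal and that $L_X=L$.

Finally, $X$ is the cofibre of a map between wedges of spheres, and so its category is at most $2$. Its rational category is at least $2$ because $L_X$ is not free (\cite[\S28]{FHT}). \fin

\pf{proof of the Corollary} Let $P$ be either a finitely presented subalgebra of $L$, or the Lie algebra $L_Y$. The injection $P\to L$ factors through some $L(m)$. In the first case this holds because $L(m)$ and $L$ agree in a range of degrees that grows with $m$. In the second it holds because $Y$ is compact.

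Suppose that $P$ is infinite dimensional. Then it grows exponentially, by \cite{FHT07} in the first case and by \cite[\S33]{FHT} in the second, and so it is large. By Proposition \ref{zero}(i) it contains a free pair. This contradicts Theorem \ref{t1}(iii). \fin

\head{Remarks. 1.} In the language of \cite{FH}, $L$ is a complete enriched Lie algebra whose quadratic model has category $2$, and whose profree subalgebras all have dimension at most $1$.

{\bf 2.} Each $L(m)$ contains free pairs, so that the infinitely many cells are essential to this construction. It gives no information on the conjecture for finite complexes or for noetherian local rings.

{\bf 3.} As in the conjecture, the subalgebras considered are graded and defined over $\Q$. We make no assertion about inhomogeneous pairs, or about $L\otimes\mathbb R$.

\section*{Appendix: Restricted Lie algebras and inert attachments}

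We collect the standard facts used above. For restricted Lie algebras see \cite[Chap.~V]{J}. Recall that $K$ is the space of primitive elements of $u(K)$, and that $u(\Lp(V))=T(V)$.

\head{(A1)} By the Poincar\'e--Birkhoff--Witt theorem, the ordered monomials with exponents $<p$ in a basis of $K$ are a basis of $u(K)$. Thus $u(K)$ is free over $u(K_1)$ for every subalgebra $K_1$. If $t_1,\dots,t_s$ is a basis of a complement of $K_1$, and $E$ is the span of the $t^\alpha=t_1^{\alpha_1}\cdots t_s^{\alpha_s}$, $0\leq\alpha_i<p$, then
$$u(K)=u(K_1)\otimes E\qquad\mbox{and}\qquad\chi_{K_1}=E(q)\chi_K.$$
The finite dimension of $E$ is our reason for working in characteristic $p$.

\head{(A2)} A subalgebra of a free algebra is free on any minimal homogeneous generating space (Witt). In the graded case this holds because, by (A1), its enveloping algebra is connected and has global dimension at most one. In particular, two homogeneous elements of a free algebra which do not commute are a free pair.

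\head{(A3)} The enveloping algebra $u(K\amalg K')$ is the direct sum of the alternating tensor products of $u(K)^+$ and $u(K')^+$. Hence $\chi_{K\amalg K'}=\chi_K+\chi_{K'}-1$. For the same reason, filtrations of $K$ and $K'$ induce a filtration with $\gr(K\amalg K')=\gr K\amalg\gr K'$.

\head{(A4)} Let $V$ be a finite dimensional rational vector space in positive even degrees, and let $R=(w_i)$ be a system in $\mathbb L(V)$. If $T(V)/(R)$ has series $(1-V(q)+R(q))^{-1}$, then the projection
$$\big(\mathbb L(V\oplus\langle e_i\rangle),\ \partial e_i=w_i\big)\longrightarrow\mathbb L(V)/(R)$$
is a quasi-isomorphism (\cite{An}, \cite{HL}).

\end{document}
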